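\documentclass{article}

\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\newcommand\E{{\mathbb E}}
\newcommand\R{{\mathbb R}}
\newcommand\eps{\varepsilon}
\newcommand\op{o_{\mathrm p}}
\newcommand\floor[1]{\lfloor #1\rfloor}
\newcommand\HH{{\mathcal H}}
\newcommand\PP{{\mathsf P}}
\newcommand\NN{{\mathsf N}}
\newcommand\ZZ{{\mathsf Z}}
\DeclareMathOperator\fr{fr}
\DeclareMathOperator\mg{mag}
\DeclareMathOperator\opt{opt}
\DeclareMathOperator\dis{dis}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\minbis{MinBis}
\DeclareMathOperator\maxbis{MaxBis}
\DeclareMathOperator\maxcut{MaxCut}

\begin{document}
\title{Random regular graphs of large even degree:\\ minimum bisections and maximum cuts}
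\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The partition metric of Bollob\'as and Riordan compares sparse graphs through their balanced partitions; the simplest thing it records is the range of sizes of the bisections. Zdeborov\'a and Boettcher conjectured that for a random $d$-regular graph on $n$ vertices this range is symmetric: the minimum bisection and the maximum cut should add up to the number of edges, with error $o(n)$. Dembo, Montanari and Sen showed that the error is at most $o(\sqrt d\,)n$ as $d\to\infty$.

We prove that the conjecture nevertheless fails for every even $d\ge 2^{14}$. For these degrees we also locate, within a factor of $2$, the point at which its general form breaks down. If the edges carry independent signs with mean $s$, then the balanced ground state energy is that of the symmetric spin glass for $0\le s\le 1/\sqrt d$, and is smaller by order $n$ for $s\ge 2/\sqrt d$. The main tools are a comparison theorem for random signed graphs and an exact scaling inequality derived from it.
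\end{abstract}

\section{Introduction}

One of the ways in which Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi~\cite{BCLSV} describe convergence of dense graphs is through partitions: two graphs are close if the edge densities obtained by partitioning either one can be approximately reproduced in the other. Bollob\'as and Riordan~\cite{BR} studied the corresponding {\em partition metric} for graphs with $\Theta(n)$ edges, together with a refinement that Hatami, Lov\'asz and Szegedy~\cite{HLS} later developed under the name of local--global convergence. As pointed out in~\cite{BR}, a random graph this sparse has partitions that are far from average, and one would like to know which.

The first case is that of two parts. Write $\minbis(G)$ and $\maxbis(G)$ for the least and greatest numbers of edges across a partition of $V(G)$ into two parts whose sizes differ by at most one, and $\maxcut(G)$ for the greatest number with no restriction on the sizes. If $G$ is $d$-regular, then the sizes of its bisections fill the interval from $\minbis(G)$ to $\maxbis(G)$ with gaps of at most $2d$, so for two parts this interval is all that the partition metric sees. A typical bisection cuts about half of the edges. When $G$ is the uniformly random $d$-regular graph $G_{n,d}$, is the interval centred at this value?

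Zdeborov\'a and Boettcher~\cite{ZB}, building on work in physics going back to Fu and Anderson~\cite{FA}, conjectured that it is. More precisely, they conjectured that for each fixed $d$,
\begin{equation}\label{zb}
 \minbis(G_{n,d})+\maxcut(G_{n,d})=dn/2+o(n).
\end{equation}
They supported this with the cavity method and with simulations for $3\le d\le 10$. They also noted that the analogue for $G(n,c/n)$ is false, and attributed this to the variation in the degrees.

The strongest rigorous evidence for \eqref{zb} concerns large degrees. Dembo, Montanari and Sen~\cite{DMS} proved that the two terms, divided by $n$, are $d/4\mp P_*\sqrt{d/4}+o(\sqrt d\,)$, with the same Parisi constant $P_*$ in both. For fixed $d$, Bayati, Gamarnik and Tetali~\cite{BGT} showed that $\maxcut(G_{n,d})/n$ converges, Huang~\cite{Huang} did the same for $\maxbis$, and Aronow and Lopatto~\cite{AL} have recently shown that the two limits agree. Upper bounds on the maximum cut were obtained by Coja-Oghlan, Loick, Mezei and Sorkin~\cite{CLMS} and by Harangi~\cite{Harangi}. None of these results decides \eqref{zb}; see Bandeira~\cite{Bandeira} for a recent account of the problem.

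Here we show that \eqref{zb} fails for every sufficiently large even $d$: the interval reaches further down than up. Informally, two effects combine. First, allowing the two sides to differ in size by $wn$ gives a saving of order $w^2n$, however small the constant $w$ may be. Secondly, one can arrange for linearly many vertices to have exactly half of their edges cut. Such vertices change sides at no cost, so they can absorb the imbalance. The first effect is the hard one to establish. We shall need $w$ to be exponentially small in $d$, far below the accuracy of the known large-degree estimates, so every comparison we make must have error $o(n)$ for fixed $d$.

Before going further, let us fix some notation. A {\em signed graph} is a multigraph with a sign $J_e=\pm1$ on each edge. A {\em state} $\sigma$ assigns a {\em spin} $\sigma_v=\pm1$ to each vertex. An edge $e=uv$ is {\em frustrated} if $J_e\sigma_u\sigma_v=-1$, and $\fr(\sigma)$ is the number of frustrated edges. We write $f(G)$ for the minimum of $\fr$, and call the minimizers {\em ground states}. The {\em magnetization} of $\sigma$ is $\mg(\sigma)=\sum_v\sigma_v$, and $b(G)$ is the minimum of $\fr(\sigma)$ subject to $|\mg(\sigma)|\le1$. If $G$ is $d$-regular then changing one spin changes $\fr$ by at most $d$, so
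\begin{equation}\label{pen}
 b(G)\le\min_\sigma\bigl\{\fr(\sigma)+d|\mg(\sigma)|\bigr\}\le b(G)+d.
\end{equation}
Given $g\in\{\pm1\}^{V(G)}$, the {\em gauge transformation} by $g$ replaces $J_{uv}$ by $g_ug_vJ_{uv}$ and $\sigma_v$ by $g_v\sigma_v$. It does not alter the set of frustrated edges.

From now on $d\ge4$ is a fixed even integer and $D=d/2$. Limits are taken as $n\to\infty$, and implicit constants may depend on $d$. We write {\em whp} for `with probability tending to $1$', and $\op(n)$ for a random quantity that tends to $0$ in probability when divided by $n$. We work in the configuration model of Bollob\'as~\cite{Bconf}, in which each of $n$ vertices has $d$ half-edges and these are paired uniformly at random. For $-1\le s\le1$, let $G_n(s)$ be this multigraph with independent edge signs of mean $s$.

We shall use two standard facts; see Wormald~\cite{Wormald}. First, the multigraph is simple with probability bounded away from zero, so statements holding whp carry over to $G_{n,d}$. Secondly, suppose that a function of the signed pairing changes by $O(1)$ when at most two signed edges are replaced by others on the same half-edges. Then, by the Hoeffding--Azuma inequality, for each $\eps>0$ its value on $G_n(s)$ is within $\eps n$ of its mean with probability $1-e^{-\Omega(n)}$. We refer to this as {\em concentration}; it applies to $f$ and to $b$.

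\section{Balanced cuts and spin glasses}

The minimum bisection of the underlying graph is $b(G_n(1))$, and its maximum cut is $dn/2-f(G_n(-1))$. Halfway between these two signed graphs lies the {\em spin glass} $G_n(0)$. The limit
\[
 \phi=\phi(d)=\lim_{n\to\infty}\E f(G_n(0))/n
\]
exists by a theorem of Salez~\cite{Salez}; we check the hypotheses after Lemma~\ref{l_inc}. For a fixed state, the number of frustrated edges of $G_n(0)$ is binomial with parameters $dn/2$ and $1/2$, and so is at most $dn/4-tn$ with probability at most $e^{-4t^2n/d}$. Summing over the $2^n$ states gives
\begin{equation}\label{first}
 \phi\ge \frac d4-\frac12\sqrt{d\log2}.
\end{equation}
This is all we shall need to know about the value of $\phi$.

Zdeborov\'a and Boettcher obtained \eqref{zb} from a more general prediction: once the magnetization is held at zero, the bias of the signs should be irrelevant.

\begin{conj}[\cite{ZB}]\label{c_zb}
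For every $s\in[-1,1]$ we have $b(G_n(s))=\phi n+\op(n)$.
\end{conj}

Our main result determines, up to a factor of $2$, how much positive bias this prediction can tolerate.

\begin{theorem}\label{th_bias}
Let $d\ge2^{14}$ be even.

(i) If $0\le s\le1/\sqrt d$, then $b(G_n(s))=\phi n+\op(n)$.

(ii) If $2/\sqrt d\le s\le1$, then $b(G_n(s))\le(\phi-2\cdot3^{-d})n+\op(n)$.
\end{theorem}

Part (i) is a short second moment argument; the substance lies in part (ii). The case $s=1$ will give the following.

\begin{theorem}\label{th_main}
If $d\ge2^{14}$ is even, then whp
\[
 \minbis(G_{n,d})+\maxcut(G_{n,d})\le dn/2-3^{-d}n.
\]
\end{theorem}

We have not tried to optimize the constants. The next four sections develop the tools, and the proofs are completed in Section~\ref{sec_end}.

\section{Signed matchings}

All our comparisons come from the interpolation method of Guerra and Toninelli~\cite{GT} and Franz and Leone~\cite{FL}, in the combinatorial form due to Bayati, Gamarnik and Tetali~\cite{BGT} and Salez~\cite{Salez}. That the method tolerates global constraints on the states was observed and used by Huang~\cite{Huang} and by Aronow and Lopatto~\cite{AL}. We need a version with signs and several classes of half-edges, so we give a proof. Its starting point, essentially from~\cite{BGT}, describes the effect of one new edge.

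\begin{lemma}\label{l_inc}
Let $V$ be finite, let $U:\{\pm1\}^V\to\R$, and let $W>0$. There are positive semidefinite matrices $A$ and $B$ indexed by $V$, with entries in $[-W,W]$, such that for all $i,j\in V$ and $J=\pm1$,
\[
 \min_\sigma\bigl\{U(\sigma)+W1_{\{J\sigma_i\sigma_j=-1\}}\bigr\}-\min U=\tfrac12(A_{ij}-JB_{ij}).
\]
\end{lemma}
\begin{proof}
Fix a minimizer $\sigma^*$ of $U$. For $r\ge0$, let $\Omega_r=\{\sigma:U(\sigma)\le\min U+r\}$, and write $i\sim_rj$ if $\sigma_i\sigma_j$ is constant on $\Omega_r$; this is an equivalence relation. Set
\[
 A_{ij}=\int_0^W1_{\{i\sim_rj\}}\,dr\quad\hbox{and}\quad B_{ij}=\sigma_i^*\sigma_j^*A_{ij}.
\]
The matrix of an equivalence relation is positive semidefinite, and hence so are $A$ and $B$. The left-hand side in the lemma is $\min\{W,R\}$, where $R\in[0,\infty]$ is the least value of $U-\min U$ on states with $J\sigma_i\sigma_j=1$. Now $R>r$ if and only if $i\sim_rj$ and $J\sigma_i^*\sigma_j^*=-1$. Integrating over $0\le r\le W$ gives the result.
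\end{proof}

Salez~\cite{Salez} proved that $\E h(G)/n$ converges in the configuration model whenever the graph parameter $h$ is additive over disjoint unions and its increment matrices $(h(G+ij)-h(G))_{ij}$ are uniformly bounded and conditionally negative semidefinite. Let $-h(G)$ be the average of $f$ over all signings of $G$. By Lemma~\ref{l_inc} the increment matrix is an average of matrices $-A/2$, so $\phi$ exists.

Now let $X$ be a set of $2N$ {\em ports}, each attached to an element of $V$, and partitioned into a fixed number of {\em classes} $X_a$. A {\em signed matching} $M$ is a matching on $X$, not necessarily perfect, with a sign on each edge. It defines a signed graph on $V$, with frustration $\fr_M$, and we set
\[
 \opt(M)=\min_\sigma\bigl\{U(\sigma)+W\fr_M(\sigma)\bigr\}.
\]
By a {\em probability matrix} we mean a symmetric matrix with non-negative entries summing to $1$. Let $Q$ be a probability matrix indexed by the classes, with positive row sums $\pi_a$, and let $S$ be symmetric with $|S_{ab}|\le Q_{ab}$. We say that a random signed matching has {\em profile} $(Q,S)$ if the following hold:
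\begin{itemize}
\item its distribution is invariant under all permutations of $X$ that preserve each class;
\item for all $a$, $b$ and $J$, the number of ordered pairs in $X_a\times X_b$ joined by an edge of sign $J$ is $(Q_{ab}+JS_{ab})N+\op(N)$ as $N\to\infty$.
\end{itemize}
This forces $|X_a|=2\pi_aN+o(N)$, so the row sums are determined by the partition.

\begin{lemma}\label{l_int}
Fix $W>0$. Let $M$ and $M'$ be random signed matchings on the same partitioned set of ports, with profiles $(Q,S)$ and $(Q',S')$. If $Q'-Q$ and $S-S'$ are positive semidefinite, then
\[
 \E\opt(M)\le\E\opt(M')+o(N),
\]
uniformly in $V$, $U$ and the way in which the ports are attached.
\end{lemma}
\begin{proof}
The {\em kind} of an edge consists of its sign and the unordered pair of classes that it joins. The {\em census} of a signed matching lists the number of edges of each kind. By invariance, given its census, each of $M$ and $M'$ is uniform among the signed matchings with that census. Deleting a uniformly chosen edge of a given kind preserves uniformity and changes $\opt$ by at most $W$. Comparing two censuses with their coordinatewise minimum, we see that the conditional expectation of $\opt$ is a $W$-Lipschitz function of the census in the $\ell_1$ norm.

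Fix $0<\eps<1$ and let $K=\floor{(1-\eps)N}$. To draw a kind from $(Q,S)$, choose $(a,b,J)$ with probability $(Q_{ab}+JS_{ab})/2$. For $0\le i\le K$, draw $i$ kinds from $(Q',S')$ and $K-i$ from $(Q,S)$, all independently, and let $M_i$ be uniform with the resulting census. Since $Q$ and $Q'$ have the same row sums, with probability $1-e^{-\Omega(N)}$ this census is feasible and leaves at least $\eps\pi_aN$ ports of each class $X_a$ unmatched. If it is not feasible, let $M_i$ be empty. As $\opt$ varies by at most $WN$ over all signed matchings, the exceptional event contributes only exponentially small errors below. By the first paragraph, $\E\opt(M_0)$ and $\E\opt(M_K)$ are within $\eps WN+o(N)$ of $\E\opt(M)$ and $\E\opt(M')$, respectively.

We may generate $M_i$ and $M_{i+1}$ from a common matching $M^-$ with $K-1$ edges. The last edge has its kind drawn from $(Q,S)$ or $(Q',S')$, respectively, and joins two distinct unmatched ports chosen uniformly from the relevant classes. Condition on $M^-$, and apply Lemma~\ref{l_inc} to $U+W\fr_{M^-}$. Let $\bar A_{ab}$ and $\bar B_{ab}$ be the averages of $A$ and $B$ over all ordered pairs of unmatched ports in $X_a\times X_b$. The matrices $\bar A$ and $\bar B$ are positive semidefinite, and omitting pairs of equal ports changes their entries by $O(1/N)$. Hence
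\[
 \E\opt(M_{i+1})-\E\opt(M_i)=\tfrac12\E\Bigl(\tr\bigl((Q'-Q)\bar A\bigr)+\tr\bigl((S-S')\bar B\bigr)\Bigr)+O(1/N).
\]
Both traces are non-negative. Summing over $i$ gives $\E\opt(M_0)\le\E\opt(M_K)+O(1)$, and the result follows since $\eps$ was arbitrary.
\end{proof}

The simplest application has a single class, consisting of all half-edges, with $W=1$. Taking $U=0$, and then $U=d|\mg|$ together with \eqref{pen}, we find that for $s\ge s'$,
\begin{equation}\label{mono}
 \E f(G_n(s))\le\E f(G_n(s'))+o(n)\quad\hbox{and}\quad\E b(G_n(s))\le\E b(G_n(s'))+o(n).
\end{equation}
This is enough for the easy half of Theorem~\ref{th_bias}. The second moment calculation below is of a familiar kind; compare Mossel, Neeman and Sly~\cite{MNS}.

\begin{proof}[Proof of Theorem~\ref{th_bias}(i)]
The distribution of $G_n(0)$ is invariant under gauge transformations, so a uniformly chosen ground state is uniformly distributed on $\{\pm1\}^n$. By \eqref{pen}, it follows that $\E b(G_n(0))\le\E f(G_n(0))+O(\sqrt n)$. The upper bound now follows from \eqref{mono} and concentration.

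For the lower bound, apply a uniformly random gauge transformation to $G_n(s)$; this does not change $f$. The result has density
\[
 L=2^{-n}\sum_g\prod_{e=uv}(1+sJ_eg_ug_v)
\]
with respect to the distribution of $G_n(0)$, and $\E L^2=\E\prod_{e=uv}(1+s^2\sigma_u\sigma_v)$, where $\sigma$ is uniform and independent of the pairing. Condition on $\sigma$, with $\mg(\sigma)=mn$. Generate the pairing by listing the half-edges in random order and pairing consecutive ones. The spins along the list are distributed as independent signs of mean $m$ conditioned on their sum taking its most likely value, an event of probability at least $1/(dn+1)$. Thus the conditional expectation of the product is at most
\[
 (dn+1)(1+s^2m^2)^{dn/2}\le(dn+1)e^{m^2n/2}.
\]
Each of the $n+1$ values of $m$ has probability at most $e^{-m^2n/2}$, so $\E L^2=O(n^2)$. For $\eps>0$, the event $f\le(\phi-\eps)n$ is exponentially unlikely in $G_n(0)$, and hence, by the Cauchy--Schwarz inequality, in $G_n(s)$. As $b\ge f$, we are done.
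\end{proof}

\section{Splitting vertices}

Lemma~\ref{l_int} lets us rearrange edges. Since $d$ is even, we can also cut every vertex into two halves and use the same lemma to rearrange the halves. This device, reminiscent of reflection positivity~\cite{FILS}, leads to a general comparison theorem.

A {\em type} is a pair $(m,t)$ of integers with $m\in\{-d,-d+2,\ldots,d\}$. A vertex of this type has {\em weight} $t$, and its half-edges carry signs summing to $m$. Given a finitely supported probability distribution $\nu$ on types, let $G_n[\nu]$ be formed as follows: choose the types of the $n$ vertices independently from $\nu$, pair the half-edges uniformly, and give each edge the product of the signs of its two half-edges. By a {\em penalty} we mean a $d$-Lipschitz function $\Pi:\R\to\R$, which may depend on $n$. Writing $t_v$ for the weight of $v$, set
\[
 F_n(\nu,\Pi)=\E\min_\sigma\Bigl\{\fr(\sigma)+\Pi\Bigl(\sum_vt_v\sigma_v\Bigr)\Bigr\},
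\]
the expectation being over $G_n[\nu]$. All error terms below are uniform over penalties.

Since the pairing is uniform, it does not matter which half-edges at a vertex receive which signs. Also, changing the type of one vertex within a fixed finite set changes the minimum by $O(1)$. Thus, for distributions on a fixed finite set, $F_n(\nu,\Pi)/n$ is Lipschitz in $\nu$ with respect to total variation distance. For the same reason, at a cost of $o(n)$ we may assign types from this set in any way that is independent of the pairing and has empirical distribution converging to $\nu$ in probability.

The {\em symbol} of $\nu$ is the function
\[
 \widehat\nu(\theta,\omega)=\sum_{(m,t)}\nu(m,t)\cos(m\theta+t\omega).
\]
Replacing the type $a$ of a vertex by $-a$ amounts to a gauge transformation, so two distributions with the same symbol have the same value of $F_n$.

\begin{theorem}\label{th_comp}
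If $\widehat\nu\le\widehat{\nu'}$ everywhere on $\R^2$, then $F_n(\nu,\Pi)\le F_n(\nu',\Pi)+o(n)$.
\end{theorem}

The proof uses the following result of Scheiderer and Wenzel~\cite{SW} on polynomials that are non-negative on a circular cylinder.

\begin{theorem}[\cite{SW}]\label{th_sw}
Let $\mathcal R$ be the ring of functions of $(\tau,\omega)\in\R^2$ that are real polynomials in $\tau$, $\cos\omega$ and $\sin\omega$. Every non-negative element of $\mathcal R$ is a finite sum of squares of elements of $\mathcal R$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th_comp}]
A {\em half-type} is a pair $(m,t)$ of integers with $m\in\{-D,-D+2,\ldots,D\}$. The types are exactly the differences of two half-types. If $R$ is a real symmetric matrix indexed by a finite set $\HH$ of half-types, write
\[
 \widehat R(\zeta)=\sum_{a,b\in\HH}R_{ab}\cos\bigl((a-b)\cdot\zeta\bigr),\qquad\zeta=(\theta,\omega).
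\]
For a probability matrix $Q$, let $\nu_Q$ be the distribution of $a-b$ when $(a,b)$ has distribution $Q$. Its symbol is $\widehat Q$.

We claim first that if $Q$ and $Q'$ are probability matrices with the same positive row sums $\pi_a$, and $Q'-Q$ is positive semidefinite, then
\begin{equation}\label{glue}
 F_n(\nu_Q,\Pi)\le F_n(\nu_{Q'},\Pi)+o(n).
\end{equation}
Take $2n$ {\em half-vertices}, of which $2\pi_an+O(1)$ have half-type $a$. A half-vertex of half-type $(m,t)$ has its own spin, weight $t$, and $D$ half-edges with signs summing to $m$. Pair all $dn$ half-edges uniformly, and let $U$ be the resulting frustration plus the penalty of the weighted sum of the $2n$ spins. Attach one port to each half-vertex, its class being the half-type. Independently of the pairing, let $M$ be a random perfect matching of the ports with all signs $-1$ and with profile $(Q,-Q)$. To obtain such an $M$, fix a perfect matching with the right census up to $O(1)$, and permute each class at random.

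Choose $W>D+2d\max|t|$, the maximum being over $\HH$. If a state frustrates an edge of $M$, then changing the spin at one end of this edge lowers $U+W\fr_M$. Hence every minimizer gives opposite spins to half-vertices joined by $M$. A pair with half-types $a$ and $b$ therefore behaves as a single vertex of type $a-b$, and
\[
 \E\opt(M)=F_n(\nu_Q,\Pi)+o(n).
\]
The same holds for a matching $M'$ with profile $(Q',-Q')$. Conditioning on the pairing and applying Lemma~\ref{l_int} proves \eqref{glue}.

Next we represent $P=\widehat{\nu'}-\widehat\nu$ by a positive semidefinite matrix. For $|\theta|<\pi/2$ set $\tau=\tan\theta$, so that
\begin{equation}\label{tan}
 (1+i\tau)^j(1-i\tau)^{\ell-j}=(1+\tau^2)^{\ell/2}e^{i(2j-\ell)\theta},\qquad0\le j\le\ell.
\end{equation}
Taking $\ell=d$, we see that $(1+\tau^2)^DP$ is a non-negative element of $\mathcal R$ of degree at most $d$ in $\tau$. By Theorem~\ref{th_sw} it equals $\sum_kp_k^2$ with $p_k\in\mathcal R$. Leading coefficients in a sum of real squares cannot cancel, so each $p_k$ has degree at most $D$ in $\tau$. The polynomials on the left of \eqref{tan} with $\ell=D$ form a basis for the complex polynomials of degree at most $D$. Hence there are a finite set $\HH$ of half-types and complex numbers $u_k(a)$ such that
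\[
 P(\zeta)=\sum_k\Bigl|\sum_{a\in\HH}u_k(a)e^{ia\cdot\zeta}\Bigr|^2
\]
for $|\theta|<\pi/2$, and so, by analyticity, for all $\zeta$. Since $P$ is even, averaging over $\pm\zeta$ gives $P=\widehat R$, where
\[
 R_{ab}=\re\sum_ku_k(a)\overline{u_k(b)}.
\]
This matrix is positive semidefinite. The sum of its entries is $P(0)=0$, so all its row sums vanish.

Finally, we pass from $\nu$ to $\nu'$ in small steps. Enlarging $\HH$ and padding $R$ with zeros, choose probability matrices $Q_0$ and $Q_1$ with $\widehat Q_0=\widehat\nu$ and $\widehat Q_1=\widehat{\nu'}$. Fix $0<\eps<1$, let $E$ have all entries $|\HH|^{-2}$, and set
\[
 Q(r)=(1-\eps)\bigl((1-r)Q_0+rQ_1\bigr)+\eps E.
\]
Choose an integer $K$ with $\max|R_{ab}|<K\eps|\HH|^{-2}$. For $0\le j<K$, the matrix $Q(j/K)+(1-\eps)R/K$ is a probability matrix with the same row sums as $Q(j/K)$ and the same symbol as $Q((j+1)/K)$. Thus $K$ applications of \eqref{glue} give
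\[
 F_n(\nu_{Q(0)},\Pi)\le F_n(\nu_{Q(1)},\Pi)+o(n).
\]
The two values of $F_n$ here are within $C\eps n$ of $F_n(\nu,\Pi)$ and $F_n(\nu',\Pi)$, where $C$ depends only on $d$ and $\HH$. Letting $\eps\to0$ completes the proof.
\end{proof}

\section{States with small magnetization}

If $s$ is a large enough multiple of $1/\sqrt d$ then, by \eqref{first}, the all-plus state in $G_n(s)$ already does better than the spin glass. Our aim in this section is to retain part of this advantage while forcing the magnetization to be as small as we like.

\begin{theorem}\label{th_scale}
Let $d\ge64$ be even, let $0\le x\le1/8$, and set
\[
 \Delta=\phi-\frac d4\Bigl(1-\Bigl(\frac{16x}{17}\Bigr)^2\Bigr).
\]
For every fixed integer $k\ge0$, in $G_n(x^2)$ we have
\[
 \E\min_\sigma\bigl\{\fr(\sigma)+d\bigl(|\mg(\sigma)|-2^{-k}n\bigr)_+\bigr\}\le(\phi-4^{-k}\Delta)n+o(n).
\]
\end{theorem}

The idea is to gather the bias onto a quarter of the vertices, doubling both their bias and their weight, and then to detach the other three quarters as a pure spin glass. Detaching them returns the bias to its original value, so the procedure can be repeated. The first step is modelled on the inequality $4\cos\psi\le\cos2\psi+3$. To make it exact, we need a small supply of vertices whose signs are more evenly split than usual.

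Let $\PP(x,t)$ be the distribution of the type of a vertex of weight $t$ whose half-edges have independent signs of mean $x$. Let $\NN(y)$ be that of a vertex of weight $0$ with independent signs, $D$ of mean $y$ and $D$ of mean $-y$. Set $\ZZ=\NN(0)$. As signed graphs, $G_n[\PP(x,t)]$ and $G_n[\ZZ]$ have the distributions of $G_n(x^2)$ and $G_n(0)$. With $\tau=\tan\theta$, the symbols of $\PP(x,t)$ and $\NN(y)$ are
\begin{equation}\label{symb}
 \cos^d\theta\,\re\bigl((1+ix\tau)^de^{it\omega}\bigr)\quad\hbox{and}\quad\cos^d\theta\,(1+y^2\tau^2)^D.
\end{equation}
For $0\le x\le1/4$, define
\[
 \nu(x,t)=\tfrac{16}{17}\PP(x,t)+\tfrac1{17}\NN(4x).
\]
We shall deduce Theorem~\ref{th_scale} from two lemmas, one for each step. In both, $d\ge64$ is even, $0\le x\le1/8$, and $t$ is a fixed integer.

\begin{lemma}\label{l_gather}
We have $F_n(\nu(x,t),\Pi)\le F_n\bigl(\tfrac14\nu(2x,2t)+\tfrac34\ZZ,\Pi\bigr)+o(n)$.
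\end{lemma}

\begin{lemma}\label{l_detach}
We have $F_n\bigl(\tfrac14\nu(2x,t)+\tfrac34\ZZ,\Pi\bigr)\le F_{\floor{n/4}}(\nu(x,t),\Pi)+\tfrac34\phi n+o(n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th_scale}]
Let $\Pi(z)=d(|z|-2^{-k}n)_+$. The quantity to be bounded is $F_n(\PP(x,1),\Pi)$. By \eqref{symb}, the symbol of $\PP(x,1)$ is at most that of $\NN(4x)$, and hence at most that of $\nu(x,1)$. By Theorem~\ref{th_comp} it therefore suffices to bound $F_n(\nu(x,1),\Pi)$. Set $n_k=\floor{n/4^k}$. Applying the two lemmas $k$ times each, always with the same function $\Pi$, we obtain
\[
 F_n(\nu(x,1),\Pi)\le F_{n_k}(\nu(x,2^k),\Pi)+(1-4^{-k})\phi n+o(n).
\]
In the last model the weights sum to at most $2^kn_k\le2^{-k}n$, so the all-plus state incurs no penalty. The mean sign of a half-edge is $16x/17$, so the expected number of edges frustrated by this state is
\[
 \frac{dn_k}4\Bigl(1-\Bigl(\frac{16x}{17}\Bigr)^2\Bigr)+o(n)=4^{-k}(\phi-\Delta)n+o(n).
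\]
The result follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_gather}]
By Theorem~\ref{th_comp} it suffices to compare the symbols, and by continuity we may assume that $\cos\theta\ne0$. Put $u=x\tau$ and $\beta=t\omega$. Using \eqref{symb} and removing a positive factor, we must show that $\Lambda+\Gamma\ge0$, where
\begin{align*}
 \Lambda&=3+\re\bigl((1+2iu)^de^{2i\beta}\bigr)-4\re\bigl((1+iu)^de^{i\beta}\bigr),\\
 \Gamma&=\frac{3+(1+64u^2)^D-4(1+16u^2)^D}{16}=\sum_{j=2}^D\binom Dj16^{j-1}(4^j-4)u^{2j}.
\end{align*}
Write $r=Du^2$, $R_1=(1+u^2)^D$ and $R_2=(1+4u^2)^D$. As $D\ge32$, we have $\binom D2u^4\ge31r^2/64$, so the term $j=2$ alone shows that $\Gamma\ge93r^2$.

Suppose first that $r\ge1/4$. Bounding the real parts by the moduli,
\[
 \Lambda\ge3-R_2-4R_1=-2-8r-\sum_{j=2}^D\binom Dj(4^j+4)u^{2j}.
\]
The difference $16^{j-1}(4^j-4)-(4^j+4)$ equals $172$ for $j=2$ and is positive for $j>2$. Hence $\Lambda+\Gamma\ge80r^2-8r-2>0$.

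Suppose now that $r\le1/4$. Set
\[
 \psi=d\arctan u+\beta\quad\hbox{and}\quad\gamma=d(2\arctan u-\arctan2u),
\]
so that $\Lambda=3+R_2\cos(2\psi-\gamma)-4R_1\cos\psi$. The derivative of $2\arctan u-\arctan2u$ lies between $0$ and $6u^2$, so $|\gamma|\le4D|u|^3$ and
\[
 \gamma^2\le16r^3/D\le r^3/2.
\]
Let $c=1-\cos\psi$. Then $\cos2\psi=1-4c+2c^2$ and $|\sin2\psi|\le2\sqrt{2c}$, so by Taylor's theorem,
\[
 \cos2\psi-\cos(2\psi-\gamma)\le2\sqrt{2c}\,|\gamma|+\gamma^2/2\le2\sqrt{cr^3}+r^2\le rc+2r^2.
\]
It follows that
\[
 \Lambda\ge(3+R_2-4R_1)-4(R_2-R_1)c+R_2(2c^2-rc-2r^2).
\]
The first bracket is a polynomial in $u^2$ with non-negative coefficients. Also $R_1/R_2\ge(1-3u^2)^D\ge1-3r$, and $R_2\le e^{4r}<3$. Therefore
\[
 \Lambda\ge R_2(2c^2-13rc-2r^2)\ge-24R_2r^2\ge-72r^2.
\]
Since $\Gamma\ge93r^2$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_detach}]
Divide the vertices into a set $V_1$ of size $\floor{n/4}$ and its complement $V_2$. Give a fixed set of $\floor{16|V_1|/17}$ vertices of $V_1$ their signs and weights according to $\PP(2x,t)$, the rest of $V_1$ according to $\NN(8x)$, and $V_2$ according to $\ZZ$. With a uniform pairing, the expected optimum is the left-hand side in the lemma, up to $o(n)$.

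Take the half-edges as ports, with $W=1$ and $U(\sigma)=\Pi(\sum_vt_v\sigma_v)$. There are four classes: three within $V_1$, in which the signs have means $y_1=2x$, $y_2=8x$ and $y_3=-8x$, and one for $V_2$, with $y_4=0$. If $\pi_a$ is the limiting proportion of ports in class $a$, then $\pi_4=3/4$, and the signed pairing has profile
\[
 Q_{ab}=\pi_a\pi_b,\qquad S_{ab}=\pi_a\pi_by_ay_b.
\]
For comparison, halve all the means $y_a$, and pair the half-edges of $V_1$ and of $V_2$ separately. The new profile has $Q'_{ab}=4\pi_a\pi_b$ for $a,b\le3$, has $Q'_{44}=3/4$, and has all other entries of $Q'$ zero. Moreover $S'_{ab}=Q'_{ab}y_ay_b/4=S_{ab}$. Given $z\in\R^4$, put $p=\sum_{a\le3}\pi_az_a$ and $q=\pi_4z_4$. Then
\[
 z^T(Q'-Q)z=4p^2+\tfrac43q^2-(p+q)^2=\tfrac13(3p-q)^2\ge0,
\]
so Lemma~\ref{l_int} applies. In the new model no edges join $V_1$ to $V_2$, and $U$ depends only on the spins in $V_1$. Its expected optimum is thus $F_{\floor{n/4}}(\nu(x,t),\Pi)+\phi|V_2|+o(n)$.
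\end{proof}

\section{Free vertices}

It remains to remove a small magnetization without paying for it. Call a vertex {\em free} in a given state if it has no loop and exactly $D$ of its edges are frustrated. Free vertices are conspicuous in simulations of spin glasses of even degree; see Boettcher~\cite{Boettcher}. We show that they have positive density, using the usual way of enlarging a regular graph, in which $D$ edges are subdivided and the new vertices identified. Set
\[
 \rho=(\phi/D)^D,
\]
which is positive by \eqref{first}.

\begin{lemma}\label{l_free}
The expected number of free vertices in a uniformly chosen ground state of $G_n(0)$ is at least $(\rho-o(1))n$.
\end{lemma}
\begin{proof}
Fix a vertex $v$ of $G=G_n(0)$, and condition on the event, of probability $1-o(1)$, that it has no loop. Let $h_1,\ldots,h_d$ be the partners of its half-edges, in order. Form $G'$ by deleting $v$ and, for $1\le i\le D$, joining $h_{2i-1}$ to $h_{2i}$ by an edge $e_i$ whose sign is the product of the signs of the two edges that it replaces. On pairings, this operation is a bijection onto the pairings on $n-1$ vertices equipped with a list of $D$ distinct oriented edges. Thus $G'$ has the distribution of $G_{n-1}(0)$ and, given $G'$, the set $\{e_1,\ldots,e_D\}$ is a uniformly random set of $D$ edges.

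Let $\sigma$ be a state of $G'$. If $\sigma$ frustrates $e_i$ then, for either value of $\sigma_v$, exactly one of the two corresponding edges of $G$ is frustrated. Hence neither extension of $\sigma$ to $G$ has smaller frustration than $\sigma$. If $\sigma$ frustrates every $e_i$, then both extensions have the same frustration as $\sigma$, and $v$ is free in both.

Let $\Omega$ be the set of ground states of $G'$, and $\Omega_0$ the set of those that frustrate every $e_i$. If $\Omega_0$ is non-empty, then $f(G)=f(G')$, so every ground state of $G$ restricts to a member of $\Omega$. In this case $G$ has at most $2|\Omega|$ ground states, and $v$ is free in at least $2|\Omega_0|$ of them. The probability that $v$ is free is therefore at least
\[
 \E\frac{|\Omega_0|}{|\Omega|}=\E\binom{f(G')}D\Big/\binom{D(n-1)}D,
\]
which tends to $\rho$ since $f(G')=\phi n+\op(n)$.
\end{proof}

To carry free vertices through Lemma~\ref{l_int}, we must describe their usefulness by a function that does not depend on the pairing. For this we give each half-edge a spin of its own. Let $C$ be a set of vertices, and let $\xi$ assign a spin $\xi_h$ to each half-edge $h$ at $C$. An edge $hh'$ of sign $J$ is frustrated by $\xi$ if $J\xi_h\xi_{h'}=-1$. For $\sigma\in\{\pm1\}^C$, let $\dis(\xi,\sigma)$ be the number of half-edges whose spin differs from that of their vertex. Set $w=\rho/(4d)$ and
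\begin{equation}\label{UC}
 U_C(\xi)=\max_{|z|\le w|C|}\ \min_{\sigma\in\{\pm1\}^C}\bigl\{\dis(\xi,\sigma)+d|\mg(\sigma)-z|\bigr\},
\end{equation}
the maximum being over real $z$. Thus $U_C$ pays in advance for adjusting the magnetization to any value in a given range. In the spin glass this costs essentially nothing; we shall need the same conclusion in the presence of a slight negative bias.

\begin{lemma}\label{l_reserve}
Let $C$ be the vertex set of $G_n(-1/(2d))$. Then
\[
 \E\min_\xi\bigl\{U_C(\xi)+\fr(\xi)\bigr\}\le\phi n+o(n).
\]
\end{lemma}
\begin{proof}
Concentration applies to this minimum, so it suffices to show that it is at most $\phi n+o(n)$ with probability bounded away from zero.

Start from $G=G_n(0)$, with signs $J$, and a uniformly chosen ground state $\sigma$. Let $I$ be a largest independent set of free vertices. By Lemma~\ref{l_free}, for large $n$ there are at least $\rho n/2$ free vertices with probability at least $\rho/3$. In that case
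\begin{equation}\label{Ibig}
 |I|\ge\rho n/(2d+2).
\end{equation}

We first use a gauge transformation to introduce the bias. Independently of everything so far, mark each edge with probability $1/(2d)$, and let $T$ be the spanning subgraph of marked edges. The expected number of marked paths with $\ell$ edges starting at a given vertex is at most $2^{-\ell}$. This has two consequences. First, the sum of the squares of the orders of the components of $T$ has expectation at most $2n$. Secondly, since the expected number of cycles of each fixed length in $G$ is $O(1)$, only $\op(n)$ edges lie on cycles of $T$.

Take a spanning tree of each component of $T$, by a rule depending only on $T$. Choose $g\in\{\pm1\}^C$ uniformly, subject to $g_ug_vJ_{uv}=-1$ on every edge of these trees. Let $J'$ and $\sigma'$ be the gauge transforms of $J$ and $\sigma$ by $g$. Define $J''$ to be $-1$ on $T$ and to agree with $J'$ elsewhere. The choice of $g$ involves no signs outside $T$, so the signs $J''$ are independent with mean $-1/(2d)$. They differ from $J'$ on only $\op(n)$ edges. Also, given $G$, $\sigma$, $I$ and $T$, the restrictions of $g$ to the components of $T$ are independent, each determined up to a uniformly random sign. Hence $\sum_{v\notin I}\sigma'_v$ has second moment at most $2n$, and so is $\op(n)$.

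Now define $\xi$. At a vertex $v\notin I$, give every half-edge the spin $\sigma'_v$. At a vertex of $I$, choose the spin of each half-edge so that its edge is not frustrated with respect to $J'$; this is possible because $I$ is independent. With respect to $J''$ we then have
\[
 \fr(\xi)=f(G)-D|I|+\op(n).
\]
At each vertex of $I$, exactly $D$ half-edges have each spin. Consequently, every state $\sigma''$ that agrees with $\sigma'$ outside $I$ has $\dis(\xi,\sigma'')=D|I|$. The magnetizations of these states run, in steps of $2$, from $-|I|+\op(n)$ to $|I|+\op(n)$. Since $w<\rho/(2d+2)$, it follows from \eqref{Ibig} that $U_C(\xi)\le D|I|+d$ with probability at least $\rho/3-o(1)$. Adding the two bounds completes the proof.
\end{proof}

\section{Restoring the balance}\label{sec_end}

We now divide the graph into a large part, which supplies the saving, and a small part, which absorbs the magnetization. Lemma~\ref{l_int} does not allow both parts to keep a positive bias; this is the reason for the negative bias in Lemma~\ref{l_reserve}.

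\begin{proof}[Proof of Theorem~\ref{th_bias}(ii)]
By \eqref{mono} and concentration, it suffices to bound $\E b(G_n(s))$ for $s=2/\sqrt d$. Set $\alpha=1/(200d)$, let $C$ be a set of $\floor{\alpha n}$ vertices, and let $Y$ consist of the remaining vertices. With $w=\rho/(4d)$ as before, let $k$ be the least integer such that $2^{-k}\le w\alpha/2$. Then $2^{-k}|Y|\le w|C|$ for large $n$.

Give a spin $\sigma_v$ to each $v\in Y$, and a spin $\xi_h$ to each half-edge at $C$. Take the half-edges as ports, each attached to the spin of its vertex if this lies in $Y$, and to its own spin otherwise. Let $W=1$ and
\[
 U(\sigma,\xi)=d\bigl(|\mg(\sigma)|-2^{-k}|Y|\bigr)_++U_C(\xi).
\]
We claim that if $M$ is any signed pairing of the half-edges and $G$ is the resulting signed graph on $Y\cup C$, then
\begin{equation}\label{bopt}
 b(G)\le\opt(M).
\end{equation}
Indeed, given $(\sigma,\xi)$, let $z$ be the point of $[-2^{-k}|Y|,2^{-k}|Y|]$ nearest to $-\mg(\sigma)$, and let $\sigma^C$ attain the minimum in \eqref{UC} for this $z$. The state $(\sigma,\sigma^C)$ of $G$ frustrates at most $\fr_M(\sigma,\xi)+\dis(\xi,\sigma^C)$ edges. Its magnetization has absolute value at most
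\[
 \bigl(|\mg(\sigma)|-2^{-k}|Y|\bigr)_++|\mg(\sigma^C)-z|.
\]
Thus \eqref{bopt} follows from \eqref{pen}.

Divide the ports into two classes, according to whether they lie at $Y$ or at $C$. With $\pi=(1-\alpha,\alpha)^T$, the signed pairing of $G_n(s)$ has profile $Q=\pi\pi^T$, $S=s\pi\pi^T$. Define $x>0$ by $x^2=0.98s$, and let $M'$ be the signed pairing given by independent copies of $G_{|Y|}(x^2)$ on $Y$ and $G_{|C|}(-1/(2d))$ on $C$. Its profile is
\[
 Q'=\diag(1-\alpha,\alpha),\qquad S'=\diag\bigl(0.98s(1-\alpha),-100\alpha^2\bigr).
\]
For $z\in\R^2$ we have $z^T(Q'-Q)z=\alpha(1-\alpha)(z_1-z_2)^2\ge0$. Writing $p=(1-\alpha)z_1$ and $q=\alpha z_2$, we also have
\begin{align*}
 z^T(S-S')z&=s(p+q)^2-\frac{0.98s}{1-\alpha}p^2+100q^2\\
 &\ge s\bigl((p+q)^2-0.99p^2+100q^2\bigr)\ge s(p/10+10q)^2\ge0.
\end{align*}
Hence, by \eqref{bopt} and Lemma~\ref{l_int}, $\E b(G_n(s))\le\E\opt(M')+o(n)$.

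The quantity $\opt(M')$ is the sum of a minimum over the spins in $Y$ and a minimum over those at $C$. Since $d\ge2^{14}$, we have $x^2=1.96/\sqrt d\le1/64$, so Theorem~\ref{th_scale} applies to the first. By \eqref{first}, its constant satisfies
\[
 \Delta\ge\frac{\sqrt d}4\Bigl(\frac{256}{289}\cdot1.96-2\sqrt{\log2}\Bigr)\ge\frac{0.07\sqrt d}4>1.
\]
Applying Lemma~\ref{l_reserve} to the second minimum, we obtain
\[
 \E b(G_n(s))\le(\phi-4^{-k})|Y|+\phi|C|+o(n)\le(\phi-4^{-k}/2)n+o(n).
\]
Finally, \eqref{first} gives $\phi/D\ge0.49$, so $\rho^2\ge0.49^d$. As $2^{-k}>w\alpha/4=\rho/(3200d^2)$, we have
\[
 \frac{4^{-k}}2\ge\frac{0.49^d}{2\cdot3200^2d^4}\ge2\cdot3^{-d},
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main}]
By \eqref{mono} and concentration, $f(G_n(-1))\ge\phi n-\op(n)$. Thus the maximum cut of the configuration multigraph is at most $(d/2-\phi)n+\op(n)$. By Theorem~\ref{th_bias}(ii) with $s=1$, its minimum bisection is at most $(\phi-2\cdot3^{-d})n+\op(n)$. Adding these bounds and conditioning on simplicity gives the result.
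\end{proof}

\section{Further questions}

Our argument does not cover odd degrees, or even degrees below $2^{14}$. The second restriction comes from the need for room to double the bias. The first seems more serious: when $d$ is odd, every symbol changes sign under $\theta\mapsto\theta+\pi$, so no two distinct symbols are comparable and Theorem~\ref{th_comp} has no useful analogue. The mechanism itself does not appear to depend on parity, since pairs of adjacent vertices can play the role of free vertices.

\begin{conj}
For every $d\ge3$ there is a $\delta>0$ such that whp
\[
 \minbis(G_{n,d})+\maxcut(G_{n,d})\le(d/2-\delta)n.
\]
\end{conj}

For large even $d$, the best possible $\delta$ is at least $3^{-d}$, and is $o(\sqrt d\,)$ by~\cite{DMS}. The only exponential loss in our proof occurs in Lemma~\ref{l_free}, so a positive answer to the following question would give a polynomial lower bound.

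\begin{question}
Is there a constant $K$ such that Lemma~\ref{l_free} holds with $d^{-K}$ in place of $\rho$ for every even $d\ge4$?
\end{question}

Finally, let $s_d$ be the supremum of those $s\ge0$ for which Conjecture~\ref{c_zb} holds. Theorem~\ref{th_bias} shows that $1\le s_d\sqrt d\le2$ for large even $d$. The lower bound is the analogue, for signs, of the threshold $\sqrt c$ proposed in~\cite{BR} for a planted bisection in $G(n,c/n)$ to become visible. It would be interesting to know whether, asymptotically, the balanced ground state responds to the bias as soon as the bias can be detected at all.

\begin{question}
Does $s_d\sqrt d$ tend to $1$ as $d\to\infty$ through even values?
\end{question}

\end{document}
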